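\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\C{\mathbf{C}}
\newcommand\Q{\mathbf{Q}}
\newcommand\Z{\mathbf{Z}}
\newcommand\F{\mathbf{F}}
\newcommand\bM{\mathbf{M}}
\newcommand\bN{\mathbf{N}}
\newcommand\bz{\mathbf{z}}
\newcommand\tG{\widetilde{G}}
\newcommand\smat[4]{\left(\begin{smallmatrix}#1&#2\\ #3&#4\end{smallmatrix}\right)}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Eisenstein series and simultaneous vanishing]{Products of Eisenstein series and simultaneous vanishing of central values}
\author{Claude}
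\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Borisov and Gunnells, a newform $f$ of weight $2$ is reached by products of two weight $1$ Eisenstein series exactly when $L(f,1)\ne0$. We study this condition in level $Mp^n$, for characters of $p$-power order and conductor. Let $\chi$ be an odd quadratic character equal to $1$ at the primes dividing $Mp$. We show that $L(f,1)$ and $L(f\otimes\chi,1)$ vanish together only for a proportion of forms that decreases exponentially with $n$. The reason is that the two classes of Kato almost always form a basis of the Galois cohomology at $p$. We also obtain a partial result on ranks of modular Jacobians.
\end{abstract}

\maketitle

\section{Introduction}

Borisov and Gunnells \cite{BG} determined which cusp forms of weight $2$ on $\Gamma_1(N)$ are, up to an Eisenstein series, sums of products of two Eisenstein series of weight $1$. A newform $f$ has this property if and only if $L(f,1)\ne0$. The products satisfy the Manin relations, and Khuri-Makdisi and Raji \cite{KR} explained this by expressing the inner product of a cusp form with such a product in terms of periods. What remains is to decide how large the span is. One expects it to contain almost every newform of nontrivial character.

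The method of moments gives nonvanishing for a positive proportion of forms in families of this kind; see for instance \cite{Dj,BF}. Rohrlich \cite{Ro} treated all but finitely many twists of $p$-power conductor of one fixed form. Recently, Jin \cite{Jin} and Xue \cite{Xue} obtained complete and density one results in level one, using forms of half-integral weight modulo $2$. Their method requires self-duality.

In this article we prove a density one theorem for families that are not self-dual. Fix a prime $p$ and an integer $M$ prime to $p$. Fix also two primitive real characters, $\chi_0$ even (possibly trivial) and $\chi_1$ odd, with
\begin{equation}\label{split}
\chi_0(\ell)=\chi_1(\ell)=1\qquad\text{for every prime }\ell\mid Mp.
\end{equation}
Let $\omega$ be an even character of $p$-power order, whose conductor is a large power of $p$ dividing $p^n$. The dimension of $S_2(Mp^n,\omega)$ has order $p^n$. We show that
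\begin{equation}\label{intro}
\#\{\text{newforms } f\in S_2(Mp^n,\omega): L(f\otimes\chi_0,1)=L(f\otimes\chi_1,1)=0\}\ll (3/4)^{n/2}p^n,
\end{equation}
uniformly in $\omega$. There is no hypothesis on slopes or on residual representations. This follows from Theorem~\ref{main}, which says that a certain $2\times2$ $p$-adic regulator is almost always nonzero. In Section~\ref{s3} we deduce \eqref{intro}, a version with any finite number of twists, and the consequence for Eisenstein series. Section~\ref{s4} concerns Selmer groups and ranks.

We fall short of the expectation above in two ways. We cannot say which of the two values in \eqref{intro} is nonzero, and for $p\ge5$ the condition on the order of $\omega$ is a real restriction.

The idea is as follows. Kato \cite{Ka} lifted products of two Eisenstein series to Galois cohomology. His classes for $f\otimes\chi_0$ and $f\otimes\chi_1$ restrict at $p$ to the same plane, and the central values are their images under a linear form on it. We have no control over this form as $f$ varies. However, the independence of two vectors does not refer to it, and can be measured by the rank of a module over an Iwasawa algebra. We compute this rank in large weight and trivial character, where the two root numbers are opposite, and then specialize to weight $2$.

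Kato's classes in completed cohomology are studied in \cite{CW,Na}, and the classes of a form and its quadratic twist are used together in \cite{BSTW}. That opposite signs should give transverse lines is suggested by the local sign decomposition of \cite{BKNO}, which we do not use. The dimension estimates follow Harris \cite{Ha} and Marshall \cite{Ma}, and the induction on $M$ imitates the killing of ramification in \cite{KW}.

\subsection*{Notation}
We fix an isomorphism $\overline\Q_p\cong\C$. Implied constants may depend on $M,p,\chi_0,\chi_1$. Let $D$ be the product of the conductors of the $\chi_i$, and put
\[
\beta=(2+p^{-2})/3\le3/4.
\]

Let $K=GL_2(\Z_p)$ and $K_m=1+p^mM_2(\Z_p)$, and let $\mu$ be the torsion subgroup of the center of $K$. Put $\tG=K/\mu$ and $G=PGL_2(\Z_p)$. The kernel $C$ of $\tG\to G$ is isomorphic to $\Z_p$. Its characters of finite order are the even Dirichlet characters whose order and conductor are powers of $p$. We call these \emph{wild}. Let $G_m$ and $T_m$ be the images in $G$ of $K_m$ and of $\diag(1+p^m\Z_p,1)$. Let $H\subset\tG$ be the inverse image of $G_2$.

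We write $\Lambda(\cdot)$ for the Iwasawa algebra over $\Z_p$. The groups $G_2$ and $H$ are torsion-free analytic pro-$p$ groups, so their Iwasawa algebras are Noetherian local domains of finite global dimension. For a finitely generated $\Lambda(\tG)[1/p]$-module $Q$, let $\rk Q$ be its rank over $\Lambda(H)$, divided by $[G:G_2]$. If $C$ acts trivially, define $\rk_GQ$ in the same way using $\Lambda(G_2)$.

For a finite dimensional representation $W$ of $\tG$ over $\overline\Q_p$, let $Q_W$ denote the coinvariants $(Q\otimes W)_K$. We use three families of representations:
\begin{itemize}
\item $W_k=\Sym^{k-2}\otimes\det^{1-k/2}$, for even $k\ge2$;
\item $I(m,\omega)$, induced from the character $\smat abcd\mapsto\omega(d)$ of the subgroup $b\equiv c\equiv0\pmod{p^m}$ of $K$, for $\omega$ wild of conductor dividing $p^{2m}$;
\item $R_m$, the regular representation of $K/\mu K_m$.
\end{itemize}

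Let $\mathcal F$ be the set of newforms of even weight, wild character, and level $Mp^n$ for some $n\ge0$. For $f\in\mathcal F$ of weight $k$, let $V_f$ be the twist by $k/2$ of its cohomological Galois representation over $\overline\Q_p$. By purity, $H^0(\Q_p,V_f)=H^2(\Q_p,V_f)=0$, the space $H^1(\Q_p,V_f)$ has dimension $2$, and the dual exponential $\exp^*$ maps it onto a line, with kernel $H^1_f(\Q_p,V_f)$.

Kato \cite[Theorem 12.5]{Ka} attaches to the newform $f\otimes\chi_i$ a class in Iwasawa cohomology, depending on a Betti class, which we take with both signed components nonzero. Specialize it at the central point and restrict to $\Q_p$. Since $\chi_i(p)=1$, this gives $z_{f,i}\in H^1(\Q_p,V_f)$, well defined up to a nonzero scalar. The same theorem gives
\begin{equation}\label{recip}
\exp^*(z_{f,i})\ne0\iff L(f\otimes\chi_i,k/2)\ne0.
\end{equation}
Let $r(f)$ be the dimension of the span of $z_{f,0}$ and $z_{f,1}$. We call $f$ \emph{exceptional} if $r(f)<2$. Since $\exp^*$ cannot kill a basis,
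\begin{equation}\label{both}
L(f\otimes\chi_0,k/2)=L(f\otimes\chi_1,k/2)=0\ \Longrightarrow\ f\text{ is exceptional}.
\end{equation}

\section{Main computation}

We shall bound the number of exceptional forms by the dimension of a space of coinvariants. We begin with two lemmas on such dimensions. Both adapt arguments of \cite{Ma}.

\begin{lemma}\label{modp}
Let $0\ne\alpha\in\F_p[[G_2]]$. The kernel of $\alpha$, acting by left translation on the functions $G_2/T_2G_m\to\F_p$, has dimension $O_\alpha(\beta^mp^{2m})$.
\end{lemma}

\begin{proof}
Let $V$ be the kernel of $\alpha$ on all locally constant functions $G_2\to\F_p$, with $G_2$ acting by right translation. Its dual is a torsion module, so $\dim V^{G_l}\le cp^{2l}$ for a constant $c$; see \cite[Section 2]{Hu}. For $2\le j\le l$, put $d(l,j)=\dim V^{T_jG_l}$.

Suppose that $l-j\ge3$, and let $s=p^{l-j-1}$. The elements $u=\smat1s01$ and $u'=\smat10s1$ lie in $G_2$, and
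\[
u\smat t001u^{-1}=\smat t{s(1-t)}01,\qquad u'\smat t001u'^{-1}=\smat t0{s(t-1)}1.
\]
Hence $T_jG_l$ and its conjugates by $u$ and $u'$ all contain $T_{j+1}G_l$, and together they generate a group containing $T_jG_{l-1}$. Their invariants are three subspaces of dimension $d(l,j)$ in a space of dimension $d(l,j+1)$, and they meet in dimension at most $d(l-1,j)$. Adding codimensions gives
\[
3d(l,j)\le2d(l,j+1)+d(l-1,j).
\]
By induction on $l-j$ we get $d(l,j)\le cp^{2l}\beta^{l-j-2}$ for $l-j\ge2$. Now take $(l,j)=(m,2)$.
\end{proof}

\begin{lemma}\label{dims}
Let $Q$ be a finitely generated $\Lambda(\tG)[1/p]$-module.
\begin{enumerate}
\item Suppose that $C$ acts trivially, and fix a smooth finite dimensional representation $\sigma$ of $G$ over $\Q_p$. Then
\[
\sum_{k\le X}\bigl|\dim Q_{\sigma\otimes W_k}-\rk_GQ\cdot\dim(\sigma\otimes W_k)\bigr|=o(X^2),
\]
and $\dim Q_{I(m,1)}=\rk_GQ\cdot\dim I(m,1)+O_Q(\beta^mp^{2m})$.
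\item For all wild $\omega$ outside a finite set depending only on $Q$,
\[
\dim Q_{I(m,\omega)}=\rk Q\cdot\dim I(m,\omega)+O_Q(\beta^mp^{2m}).
\]
\item We have $\dim Q_{R_m}=\rk Q\cdot\dim R_m+O_Q(p^{3m})$.
\item We have $\rk Q\le\rk_GQ_C$.
\end{enumerate}
\end{lemma}

\begin{proof}
The group $\tG$ has no nontrivial finite normal subgroup. So its Iwasawa algebra modulo $p$ is prime \cite[Theorem A]{AB}, and hence so is $A=\Lambda(\tG)[1/p]$. Inverting the nonzero elements of $\Lambda(H)$ turns $A$ into a simple Artinian ring, over which $Q^s$ and $A^t$ become isomorphic for some $s\ge1$ and $t=s\rk Q$. Clearing denominators gives maps $A^t\to Q^s$ and $Q^s\to A^t$ whose cokernels are torsion over $\Lambda(H)$.

Coinvariants are right exact, and $A_W=W$. A finitely generated torsion module is a quotient of a finite sum of cyclic ones, and our families of representations are closed under duality. So for (2) and (3) it suffices to show that the kernel of a fixed nonzero $\alpha\in\Lambda(H)$ on $W$ has dimension bounded by the stated error. The same reduction applies to (1), with $G$ and $G_2$ in place of $\tG$ and $H$. Statement (3) is now the theorem of Harris \cite{Ha}, since $H$ has dimension $4$.

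For (1), replace $Q$ by $Q\otimes\sigma$ to assume $\sigma=1$. We may assume that $\alpha\in\Lambda(G_2)$ is nonzero modulo $p$. The restriction of $I(m,1)$ to $G_2$ is a sum of boundedly many $G$-conjugates of the space of functions on $G_2/T_2G_m$. Lemma~\ref{modp}, applied to finitely many conjugates of $\alpha$, gives the second assertion.

For the first, pair each $W_k$ with the translates of its vector of weight zero. This embeds $\bigoplus_{k\le X}W_k$ in the functions on $G_2/T_2$. In the coordinates $\smat10{p^2x}1\smat1{p^2y}01$, the image consists of polynomials of degree less than $X$ in each variable. Let $m$ be least with $p^m\ge X$. The polynomials in the image that take values in $\Z_p$ form a stable lattice. They are $\Z_p$-combinations of the $\binom xi\binom yj$ with $i,j<p^m$, so modulo $p$ they depend only on $(x,y)$ modulo $p^m$. Thus the reduction of the lattice embeds in the functions on $G_2/T_2G_{m+2}$. By Lemma~\ref{modp}, the kernel of $\alpha$ has dimension $O(\beta^mp^{2m})=o(X^2)$.

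For (2), let $\gamma$ generate $C$ and put $S=\gamma-1$. Lift an ordered basis of $G_2$ to $h_1,h_2,h_3\in H$, and expand
\[
\alpha=\sum_\nu\alpha_\nu(S)\,(h_1-1)^{\nu_1}(h_2-1)^{\nu_2}(h_3-1)^{\nu_3},\qquad\alpha_\nu\in\Z_p[[S]].
\]
We may assume that some $\alpha_\nu$ is nonzero modulo $p$. Let $\lambda$ be the least order in $S$ of these reductions. On $I(m,\omega)$, the element $S$ acts by $\zeta-1$, where $\zeta=\omega(\gamma)^{\pm1}$. Outside a finite set of $\omega$, we have $\zeta\ne1$ and $\lambda v_p(\zeta-1)<1$. Then $(\zeta-1)^{-\lambda}\alpha$ preserves the natural lattice. On its reduction, this operator acts through the element of $\F_p[[G_2]]$ formed from the coefficients of $S^\lambda$ in the $\alpha_\nu$. That element is nonzero and independent of $\omega$. Since $\omega$ has $p$-power order, the reduction of the lattice is the same as for $I(m,1)$. So Lemma~\ref{modp} applies again.

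For (4), reducing a finite free resolution modulo $S$ shows that $\rk Q=\rk_G(Q/SQ)-\rk_GQ[S]$.
\end{proof}

\begin{definition}
Let $Y(L)$ be the modular curve over $\Q$ with full level $L$ structure, and put
\[
\widetilde\bM=\Q_p\otimes\varprojlim_nH^1\bigl(Y(MDp^n)_{\overline\Q},\Z_p(1)\bigr),
\]
the limit being taken under traces. Consider the summand fixed by $\mu$, by $GL_2(\Z/D\Z)$, and by the upper triangular subgroup of $GL_2(\Z/M\Z)$. We define $\bM$ to be its quotient by the images of the two degeneracy maps from tame level $M/\ell$, for all primes $\ell\mid M$.
\end{definition}

Manin symbols show that $\bM$ is finitely generated over $\Lambda(\tG)[1/p]$. The Galois group of $\Q$, the adelic Hecke operators $T_\ell$ for $\ell\nmid MDp$, and the adelic Atkin--Lehner operator $w_M$ all act on it, and commute with $\tG$. Since $H^1$ is right exact on an affine curve, $\bM_W$ is the $M$-new part of cohomology with coefficients in $W(1)$. Thus, for $W=\sigma\otimes W_k$ with $\sigma$ smooth, we have a Hecke decomposition
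\begin{equation}\label{ES}
\bM_W=E_W\oplus\bigoplus_{f\in\mathcal F\text{ of weight }k}V_f\otimes m_f(W).
\end{equation}
Here $E_W$ is the Eisenstein part, and $m_f(W)=(\pi_f\otimes\sigma)_K$, where $\pi_f$ is the local component of $f$ at $p$ or its contragredient. This choice of convention only exchanges $\omega$ and $\omega^{-1}$ below. Counting cusps gives
\begin{equation}\label{eis}
\dim E_{\sigma\otimes W_k}=O_\sigma(1),\qquad\dim E_{I(m,\omega)}=O(p^m),\qquad\dim E_{R_m}=O(p^{3m}).
\end{equation}
By the usual dimension formula, $\dim\bM_{I(m,\omega)}=cp^{2m}+O(p^m)$, with $c$ independent of $\omega$. So Lemma~\ref{dims} gives
\begin{equation}\label{samerank}
\rk\bM=\rk_G\bM_C.
\end{equation}

The next proposition reformulates results of Kato; compare \cite[Lemma 13.10]{Ka} and \cite{Na}.

\begin{proposition}\label{kato}
There are classes $\bz_0,\bz_1\in H^1(\Q_p,\bM)$ with the following properties.
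\begin{enumerate}
\item For every $W=\sigma\otimes W_k$ and $w\in W$, the $f$-component of $\bz_i\otimes w\in H^1(\Q_p,\bM_W)$ lies in $z_{f,i}\otimes m_f(W)$.
\item If $W=W_k$ with $k\ge12$, and $f$ has weight $k$ and level $M$, then for some $w$ this component is $z_{f,i}\otimes v$ with $v\ne0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose integers $c,d>1$, prime to $6p$ and congruent to $1$ modulo $MD$. For $L=MDp^n$ with $n\ge1$, the symbols of Siegel units $\{{}_cg_{1/L,0},{}_dg_{0,1/L}\}\in K_2(Y(L))$ are compatible under norms \cite[Proposition 2.3]{Ka}. Their Chern classes, twisted once by the Weil pairing as in \cite[8.4]{Ka}, give a global cohomology class with values in $\widetilde\bM$. Project it to the summand on which $GL_2(\Z/D\Z)$ acts by $\chi_i\circ\det$. The Weil pairing on $D$-torsion identifies this summand with the twist by $\chi_i$ of the invariant one. Now project to $\bM\otimes\chi_i$, and restrict to $\Q_p$, where $\chi_i$ is trivial. This defines $\bz_i$.

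Fix $f$, $w$, and a linear form $\phi$ on $m_f(W)$. Before projecting by $\mu$ and restricting to $\Q_p$, we can tensor $W$ with the universal character of the determinant. This exhibits $\phi(\bz_i\otimes w)$ as the restriction of the central specialization of a class $y$ in the cyclotomic Iwasawa cohomology of $f\otimes\chi_i$.

We compare $y$ with Kato's class $z$ for $f\otimes\chi_i$ at the points corresponding to $s=k-1$ and to characters $\eta$ of large $p$-power conductor. By \cite[Theorems 9.5 and 4.6]{Ka}, the dual exponential of $y$ there is a combination of products of two Eisenstein series, and its period is a product of two factors. The first is the $L$-value at $k-1$, twisted by $\chi_i\eta$, without its Euler factors at $MDp$. The second is the value under $\phi$ of a signed component of the modular symbol $\{0,\infty\}\otimes w$, after applying the smoothing operators in $c$ and $d$. For each sign, this second factor is a Laurent polynomial in $\eta(c)$ and $\eta(d)$.

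By \cite[Theorem 12.5(1)]{Ka}, the period for $z$ is the same $L$-value, with only the factor at $p$ removed. So there is an element $b$ of the cyclotomic Iwasawa algebra, with $p$ inverted, such that $y$ and $bz$ have the same dual exponentials at all these points. It is the product of the second factor and the Euler polynomials at $MD$. The Iwasawa cohomology is free of rank one \cite[Theorem 12.4]{Ka}, and these $L$-values are nonzero for almost all $\eta$, by absolute convergence if $k\ge4$ and by \cite{Ro} if $k=2$. Hence $y=bz$. This proves (1).

For (2), we need $b$ to be nonzero at the central point. The Euler polynomials are nonzero there by Deligne's bound. Take for $w$ the monomial whose period is $L(f,j)$, choosing $j\in\{k-2,k-1\}$ according to the sign required. This period is nonzero by absolute convergence. The smoothing factor is $(c^2-c^{k/2+1-j})(d^2-d^{j+1-k/2})$, which is also nonzero.
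\end{proof}

The absolute Galois group of $\Q_p$ is topologically finitely generated \cite[Theorem 7.4.1]{NSW}. Fix $a\ge2$ generators, and identify each cocycle with the $a$-tuple of its values on them.

\begin{definition}
Let $\bN_i\subset\bM^a$ be the smallest submodule that is stable under the $T_\ell$ and $w_M$, and contains the coboundaries and a cocycle representing $\bz_i$. Put
\[
Q=\bM^a/(\bN_0+\bN_1),\qquad Q'=\bM^a/\bN_1.
\]
\end{definition}

The operator $w_M$ is an involution on $\bM_C$, $Q_C$ and $Q'_C$. For $\epsilon=\pm1$, we write $\bM^\epsilon$, $Q^\epsilon$ and $Q'^\epsilon$ for the eigenspaces. Let $\mathcal B_k^\epsilon$ be the set of newforms of weight $k$ on $\Gamma_0(M)$ with eigenvalue $\epsilon$.

\begin{lemma}\label{count}
For $W=\sigma\otimes W_k$ we have
\begin{equation}\label{key}
\sum_f(2-r(f))\dim m_f(W)\le\dim Q_W-(a-2)\dim\bM_W+a\dim E_W.
\end{equation}
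Moreover,
\begin{align}
\sum_{f\in\mathcal B_k^\epsilon}(2-r(f))&=\dim Q^\epsilon_{W_k}-(a-2)\dim\bM^\epsilon_{W_k}+O(1),\label{two}\\
\#\{f\in\mathcal B_k^\epsilon:z_{f,1}=0\}&=\dim Q'^\epsilon_{W_k}-(a-\tfrac32)\dim\bM^\epsilon_{W_k}+O(1).\label{one}
\end{align}
\end{lemma}

\begin{proof}
By right exactness, the image of $(\bN_0+\bN_1)_W$ in $\bM_W^a$ has dimension $a\dim\bM_W-\dim Q_W$. It is Hecke stable, so it decomposes according to \eqref{ES}. Its Eisenstein part has dimension at most $a\dim E_W$. Its $f$-part contains the coboundaries, which have dimension $2\dim m_f(W)$. By Proposition~\ref{kato}(1), the quotient by them has dimension at most $r(f)\dim m_f(W)$. Since $\dim\bM_W\ge2\sum_f\dim m_f(W)$, this gives \eqref{key}.

If $W=W_k$ with $k\ge12$, the forms that occur have level $M$, each with $\dim m_f(W)=1$. By Proposition~\ref{kato}(2), the $f$-part then has dimension exactly $2+r(f)$. This gives \eqref{two}. For $\bN_1$ alone, the $f$-part has dimension $2$ if $z_{f,1}=0$ and $3$ otherwise, which gives \eqref{one}.
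\end{proof}

Call a set of newforms \emph{negligible} if it has $o(X^2)$ members of weight at most $X$. Let $\mathrm P(N)$ be the following assertion: the newforms on $\Gamma_0(N)$ for which $L(f\otimes\chi_0,k/2)$ and $L(f\otimes\chi_1,k/2)$ both vanish form a negligible set.

\begin{proposition}\label{rank}
If $\mathrm P(M)$ holds, then $\rk_GQ_C=(a-2)\rk_G\bM_C$.
\end{proposition}

\begin{proof}
Fix $\epsilon$. By \eqref{split}, the root number of $f\otimes\chi_i$ is $(-1)^{i+k/2}\epsilon$ for $f\in\mathcal B_k^\epsilon$. Let $\mathcal K_i$ be the class of even weights modulo $4$ for which it equals $1$. If $k\in\mathcal K_i$, the central value of $f\otimes\chi_{1-i}$ vanishes. So $\mathrm P(M)$ and \eqref{recip} show that, for all but a negligible set of forms with weight in $\mathcal K_i$,
\begin{equation}\label{signs}
\exp^*(z_{f,i})\ne0,\qquad\exp^*(z_{f,1-i})=0.
\end{equation}

By Lemma~\ref{dims}(1), the quantity \eqref{one} equals $ck+e_k$, where $\sum_{k\le X}|e_k|=o(X^2)$. The constant $c$ does not depend on the class of $k$ modulo $4$. Summing over $\mathcal K_1$ and using \eqref{signs} gives $c=0$. Summing over $\mathcal K_0$ now shows that $z_{f,1}\ne0$ for all but a negligible set of forms in these weights as well.

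In these weights, $z_{f,1}$ is killed by $\exp^*$, while outside a negligible set $z_{f,0}$ is not. Hence $r(f)=2$ for all but a negligible set of forms with weight in $\mathcal K_0$. Sum \eqref{two} over $\mathcal K_0$ and apply Lemma~\ref{dims}(1) again. We obtain $\rk_GQ^\epsilon=(a-2)\rk_G\bM^\epsilon$, and it remains to add over $\epsilon$.
\end{proof}

\begin{proposition}\label{induct}
The assertion $\mathrm P(N)$ holds whenever $\chi_0(\ell)=\chi_1(\ell)=1$ for all primes $\ell\mid N$.
\end{proposition}

\begin{proof}
We use induction on the number of primes dividing $N$. Xue \cite[Theorem 1.1]{Xue} proves the following. Let $\Delta$ be $1$ or a fundamental discriminant, and suppose that $(-1)^{k/2}\Delta>0$. Then at most $\frac98\sqrt{|\Delta|(k+1)}$ normalized cuspidal eigenforms of level one and weight $k$ have $L(f\otimes\chi_\Delta,k/2)=0$. Applying this to $\chi_0$ when $4\mid k$, and to $\chi_1$ otherwise, gives $\mathrm P(1)$.

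For the inductive step, write $N=Mp^n$ with $n\ge1$ and $p\nmid M$, and make the constructions above with this $M$ and $p$. Let $\sigma$ be the permutation representation on $\mathbf P^1(\Z/p^n\Z)$. Every newform of weight $k$ on $\Gamma_0(N)$ has $m_f(\sigma\otimes W_k)\ne0$. By Proposition~\ref{rank}, Lemma~\ref{dims}(1) and \eqref{eis}, the right side of \eqref{key} sums over $k\le X$ to $o(X^2)$. So the exceptional forms are negligible, and \eqref{both} gives $\mathrm P(N)$.
\end{proof}

We can now leave the self-dual case.

\begin{theorem}\label{main}
Let $M,p,\chi_0,\chi_1$ satisfy \eqref{split}.
\begin{enumerate}
\item There is a finite set $\Omega$ of nontrivial wild characters with the following property. For every $n$ and every wild $\omega\notin\Omega$ modulo $p^n$, the classes $z_{f,0},z_{f,1}$ form a basis of $H^1(\Q_p,V_f)$ for all but $O(\beta^{n/2}p^n)$ newforms $f\in S_2(Mp^n,\omega)$. The bound is uniform in $\omega$.
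\item Consider the forms in $\mathcal F$ of weight $2$ whose level divides $Mp^{2m}$ and whose character has conductor dividing $p^m$. The same conclusion holds for all but $O(p^{2m})$ of them.
\end{enumerate}
\end{theorem}

\begin{proof}
By Propositions~\ref{rank} and~\ref{induct}, we have $\rk_GQ_C=(a-2)\rk_G\bM_C$. Lemma~\ref{dims}(4) and \eqref{samerank} then give
\begin{equation}\label{generic}
\rk Q\le(a-2)\rk\bM.
\end{equation}

For (1), let $\Omega$ consist of the nontrivial characters excluded by Lemma~\ref{dims}(2) for $Q$ or for $\bM$, together with their inverses. Put $m=\lceil n/2\rceil$. The subgroup defining $I(m,\omega)$ is conjugate in $GL_2(\Q_p)$ to the group of matrices in $K$ that are upper triangular modulo $p^{2m}$. So each newform in question has $m_f(W)\ne0$ for $W=I(m,\omega^{\pm1})$. By \eqref{generic}, Lemma~\ref{dims}(2) and \eqref{eis}, the right side of \eqref{key} is at most $O(\beta^mp^{2m})$. For $\omega=1$, use Lemma~\ref{dims}(1) instead.

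For (2), take $W=R_m$. By Lemma~\ref{dims}(3), the right side of \eqref{key} is at most $O(p^{3m})$, and $\dim m_f(W)=\dim\pi_f^{K_m}$. For each character $\xi$ modulo $p^m$, the twist $f\otimes\xi$ again has level dividing $Mp^{2m}$ \cite[Proposition 3.1]{AL}. After the same conjugation, its new vector gives a vector in $\pi_f^{K_m}$. These vectors have distinct characters under the diagonal torus. Hence $\dim m_f(W)\ge p^{m-1}(p-1)$, and the result follows.
\end{proof}

\section{Relation to central values and Eisenstein series}\label{s3}

We first translate Theorem~\ref{main} into a statement about $L$-values. As the set of exceptions is so small, we can use many pairs of characters at once.

\begin{corollary}\label{twists}
Let $\mathcal X_0$ and $\mathcal X_1$ be finite sets of even and of odd primitive real characters, all equal to $1$ at the primes dividing $Mp$. Let $\omega$ be a wild character modulo $p^n$, outside a finite set independent of $n$. Then all but $O_{\mathcal X_0,\mathcal X_1}(\beta^{n/2}p^n)$ newforms $f\in S_2(Mp^n,\omega)$ satisfy
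\[
\prod_{\chi\in\mathcal X_0}L(f\otimes\chi,1)\ne0\qquad\text{or}\qquad\prod_{\chi\in\mathcal X_1}L(f\otimes\chi,1)\ne0.
\]
\end{corollary}

\begin{proof}
If both products vanish, then by \eqref{both} the form is exceptional for one of the finitely many pairs in $\mathcal X_0\times\mathcal X_1$.
\end{proof}

Taking one character in each set gives \eqref{intro}.

\begin{remark}\label{sum}
There are $O(p^n)$ wild characters modulo $p^n$, and those in $\Omega$ account for only $O(p^n)$ forms. So $\mathcal F$ contains $O(\beta^{n/2}p^{2n})$ exceptional forms of weight $2$ and level $Mp^n$. If $p$ is $2$ or $3$, every even character of $p$-power conductor is wild. For example, the proportion of weight $2$ newforms on $\Gamma_1(3^n)$ with $L(f,1)=L(f\otimes\chi_{-8},1)=0$ is $O((19/27)^{n/2})$.
\end{remark}

Let $\mathcal T(N)\subset S_2(\Gamma_1(N))$ be the cuspidal projection of the span of the products of two weight $1$ Eisenstein series on $\Gamma_1(N)$. For $N\ge5$, the main theorem of \cite{BG} shows that it contains every newform of level $N$ with $L(f,1)\ne0$.

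\begin{corollary}
Let $\chi$ be an odd primitive quadratic character of conductor $D$, equal to $1$ at the primes dividing $Mp$. Let $N=Mp^n\ge5$, and let $\omega$ be as in Theorem~\ref{main}(1) for the pair $(1,\chi)$. Consider the sums $F_0+F_1$ of two forms in $S_2^{\mathrm{new}}(N,\omega)$ with
\[
F_0\in\mathcal T(N),\qquad F_1\otimes\chi\in\mathcal T(ND^2).
\]
They form a subspace of $S_2^{\mathrm{new}}(N,\omega)$ of codimension $O(\beta^{n/2}p^n)$.
\end{corollary}

\begin{proof}
If $f$ is a newform of level $N$, then $f\otimes\chi$ is a newform of level $ND^2$. So by \eqref{both} this subspace contains every newform that is not exceptional.
\end{proof}

\section{Partial results on ranks}\label{s4}

Theorem~\ref{main} also gives information about the twist whose central value does vanish.

\begin{proposition}\label{selmer}
Let $f\in\mathcal F$ have weight $2$, and suppose that it is not exceptional. The Bloch--Kato Selmer group $H^1_f(\Q,V_f\otimes\chi_i)$ has dimension $0$ if $L(f\otimes\chi_i,1)\ne0$, and dimension $1$ otherwise. The sum of the two dimensions is at most $1$.
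\end{proposition}

\begin{proof}
Put $V=V_f\otimes\chi_i$, and localize its Iwasawa cohomology at the central point. Since $z_{f,i}\ne0$, Kato's class generates the localized $H^1$, which is free of rank one. By \cite[Theorem 12.5(3)]{Ka}, the length of the localized $H^2$ is at most the colength of this class plus the length of the local $H^2$ at $p$. The last term is zero because $H^2(\Q_p,V)=0$. So the localized $H^2$ vanishes, and $H^1(\Z[1/p],V)$ is a line spanned by Kato's class. This line lies in the Selmer group exactly when $\exp^*(z_{f,i})=0$. Now use \eqref{recip} and \eqref{both}.
\end{proof}

Let $J_n$ be the Jacobian of the curve between $X_1(Mp^n)$ and $X_0(Mp^n)$ whose differentials are the cusp forms of wild character. For $M=1$ and $p\le3$, it is $J_1(p^n)$.

\begin{corollary}
Let $F$ be an imaginary quadratic field in which all primes dividing $Mp$ split. Then
\[
\operatorname{rank}J_n(F)\le\bigl(1+O(\beta^{n/2})\bigr)\dim J_n.
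\]
\end{corollary}

\begin{proof}
Take $\chi_0=1$, and let $\chi_1$ be the character of $F$. The rank is at most the sum of the two Selmer dimensions over the newforms occurring in $J_n$, counted with multiplicity. There are $\dim J_n\gg p^{2n}$ terms, and by Proposition~\ref{selmer} each nonexceptional one is at most $1$.

A newform of level $M'p^j$, with $M'\mid M$, has multiplicity $O(n-j+1)$. By Remark~\ref{sum}, applied to each $M'$, there are $O(\beta^{n/2}p^{2n})$ exceptional terms. Each of these is bounded. Indeed, a Selmer dimension is at most the dimension of $H^1(\Z[1/MDp],\cdot)$ for the semisimplified residual representation, and only finitely many residual representations occur in tame level dividing $M$.
\end{proof}

We end with the two questions left open in the introduction. First, a character $\omega$ whose order is not a power of $p$ does not reduce to the trivial character, so \eqref{generic} says nothing about it. Are the two classes still almost always independent? Second, can one dispense with the twist, and show that $L(f,1)$ itself is almost always nonzero? By Theorem~\ref{main}, the class $z_{f,0}$ almost always spans a line in $H^1(\Q_p,V_f)$. What is missing is a proof that, for $\omega$ of large conductor, this line rarely coincides with $H^1_f(\Q_p,V_f)$.

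\begin{thebibliography}{BKNO25}

\bibitem[AB07]{AB} K. Ardakov and K. A. Brown, \emph{Primeness, semiprimeness and localisation in Iwasawa algebras}, Trans. Amer. Math. Soc. \textbf{359} (2007).

\bibitem[AL78]{AL} A. O. L. Atkin and W.-C. W. Li, \emph{Twists of newforms and pseudo-eigenvalues of $W$-operators}, Invent. Math. \textbf{48} (1978).

\bibitem[BF18]{BF} O. Balkanova and D. Frolenkov, \emph{Non-vanishing of automorphic $L$-functions of prime power level}, Monatsh. Math. \textbf{185} (2018).

\bibitem[BG01]{BG} L. A. Borisov and P. E. Gunnells, \emph{Toric modular forms and nonvanishing of $L$-functions}, J. Reine Angew. Math. \textbf{539} (2001).

\bibitem[BKNO25]{BKNO} A. Burungale, S. Kobayashi, K. Nakamura and K. Ota, \emph{A local sign decomposition for symplectic self-dual Galois representations of rank two}, arXiv:2508.17776.

\bibitem[BSTW24]{BSTW} A. Burungale, C. Skinner, Y. Tian and X. Wan, \emph{Zeta elements for elliptic curves and applications}, preprint, 2024.

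\bibitem[CW21]{CW} P. Colmez and S. Wang, \emph{Une factorisation de la cohomologie compl\'et\'ee et du syst\`eme de Beilinson--Kato}, preprint, 2021.

\bibitem[Dja11]{Dj} G. Djankovi\'c, \emph{Nonvanishing of the family of $\Gamma_1(q)$-automorphic $L$-functions at the central point}, Int. J. Number Theory \textbf{7} (2011).

\bibitem[Har79]{Ha} M. Harris, \emph{$p$-adic representations arising from descent on abelian varieties}, Compositio Math. \textbf{39} (1979); correction, ibid. \textbf{121} (2000).

\bibitem[Hu21]{Hu} Y. Hu, \emph{Multiplicities of cohomological automorphic forms on $GL_2$ and mod $p$ representations of $GL_2(\Q_p)$}, J. Eur. Math. Soc. \textbf{23} (2021).

\bibitem[Jin26]{Jin} S. Jin, \emph{Zagier's central period conjecture and determination of eigenforms by fixed quadratic twists}, arXiv:2612.28377.

\bibitem[Kat04]{Ka} K. Kato, \emph{$p$-adic Hodge theory and values of zeta functions of modular forms}, Ast\'erisque \textbf{295} (2004).

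\bibitem[KR17]{KR} K. Khuri-Makdisi and W. Raji, \emph{Periods of modular forms and identities between Eisenstein series}, Math. Ann. \textbf{367} (2017).

\bibitem[KW09]{KW} C. Khare and J.-P. Wintenberger, \emph{Serre's modularity conjecture (I)}, Invent. Math. \textbf{178} (2009).

\bibitem[Mar12]{Ma} S. Marshall, \emph{Bounds for the multiplicities of cohomological automorphic forms on $GL_2$}, Ann. of Math. \textbf{175} (2012).

\bibitem[Nak23]{Na} K. Nakamura, \emph{Zeta morphisms for rank two universal deformations}, Invent. Math. \textbf{234} (2023).

\bibitem[NSW08]{NSW} J. Neukirch, A. Schmidt and K. Wingberg, \emph{Cohomology of number fields}, second ed., Springer, 2008.

\bibitem[Roh84]{Ro} D. E. Rohrlich, \emph{On $L$-functions of elliptic curves and cyclotomic towers}, Invent. Math. \textbf{75} (1984).

\bibitem[Xue26]{Xue} H. Xue, \emph{Proportion of Hecke eigenforms with nonzero central $L$-values II}, arXiv:2612.44072.

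\end{thebibliography}

\end{document}
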